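\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newcommand{\Edb}{\mathbb{E}}
\newcommand{\Pdb}{\mathbb{P}}
\newcommand{\Rdb}{\mathbb{R}}
\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\supp}{\mathfrak{s}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Random ergodic averages in $L^1$]{Individual Ergodic Theorems in $L^1$ Along Random Subsequences at and Below the Density of the Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

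\begin{abstract}
Keep each integer $n\geq1$ with probability $n^{-\alpha}$, independently, and let $(n_k)_{k\geq 1}$ enumerate the resulting set. For $0<\alpha\leq\frac12$ we prove that, almost surely, the averages $\frac1m\sum_{k=1}^mT^{n_k}(x)$ satisfy a weak-type $(1,1)$-maximal inequality and converge bilaterally almost uniformly, for every semifinite von Neumann algebra $M$, every positive Dunford--Schwartz operator $T$ and every $x\in L^1(M)$. Cadilhac, Le Merdy and Zadeh obtained this for $\alpha<\frac12$ and Jordan isomorphisms. For abelian $M$ we reach every $\alpha<\frac23$, which goes beyond the known range $\alpha\leq\frac12$ for measure-preserving transformations. For all $\alpha<1$ and all $M$, convergence holds on $L\log\log L$.
\end{abstract}

\maketitle

\noindent
{\it 2020 Mathematics Subject Classification:} Primary 46L55, 37A30; Secondary 46L51, 42B25, 60G15.

\smallskip
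\noindent
{\it Key words:} random subsequences; weak-type inequalities; Dunford--Schwartz operators; non-commutative $L^p$-spaces.

\section{Introduction}

Birkhoff's theorem need not survive when an orbit is observed only along a sparse sequence of times. Along the squares, the ergodic averages converge almost everywhere on $L^p$ for $p>1$, by Bourgain \cite{B2}, but they may diverge on $L^1$, by Buczolich and Mauldin \cite{BM}. Growth alone does not explain this failure, since Christ \cite{Ch} constructed sequences of arbitrarily high polynomial growth which are good for $L^1$. It is therefore natural to ask how a typical sequence of a given growth behaves.

The usual model is the following. Let $0<\alpha<1$, let $(X_n)_{n\geq1}$ be independent $\{0,1\}$-valued random variables with means $n^{-\alpha}$, and let $n_1<n_2<\cdots$ be the integers $n$ for which $X_n=1$. Then $n_k$ almost surely has order $k^{1/(1-\alpha)}$. Bourgain \cite{B} proved that this sequence is almost surely good for $L^p$, $p>1$. LaVictoire \cite{LaV} obtained the $L^1$ theorem for $\alpha<\frac12$. Recently Burstein, Catani and Krause \cite{BCK} settled the case $\alpha=\frac12$, which has the growth of the squares. They also suggested, without proof, that their method might extend to $\alpha<\frac23$.

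On a semifinite von Neumann algebra $(M,\tau)$, the role of almost everywhere convergence is played by bilateral almost uniform (b.a.u.) convergence. The individual ergodic theorems of Yeadon \cite{Ye} and of Junge and Xu \cite{JX} hold for every positive Dunford--Schwartz operator. So does the random theorem of Le Merdy and Zadeh \cite{LZ}, which concerns $L^p(M)$ for $1<p<\infty$. At $p=1$, Cadilhac, Le Merdy and Zadeh \cite{CLZ} proved b.a.u.\ convergence along $(n_k)$ under two restrictions: $\alpha<\frac12$, and the operator is a trace-preserving Jordan isomorphism.

In this paper we remove the restriction on the operator and enlarge the range of $\alpha$, in both the non-commutative and the classical setting. Our main result, Theorem \ref{Main}, provides an event of probability one, depending only on $\alpha$, on which
\[
\frac1m\sum_{k=1}^mT^{n_k}(x)\longrightarrow P_1(x)\qquad\text{b.a.u.\ as }m\to\infty
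\]
for every positive Dunford--Schwartz operator $T$ on $M$, in each of the following cases:
\begin{itemize}
\item[(a)] $0<\alpha\leq\frac12$, $M$ is arbitrary and $x\in L^1(M)$;
\item[(b)] $0<\alpha<\frac23$, $M$ is abelian and $x\in L^1(M)$;
\item[(c)] $0<\alpha<1$, $M$ is arbitrary and $x\in L\log\log L(M)$.
\end{itemize}
Here $P_1(x)$ is the limit of the ordinary ergodic averages. In cases (a) and (b) we also prove the weak-type $(1,1)$-maximal inequality. Case (a) contains the convergence theorems of \cite{LaV}, \cite{CLZ} and \cite{BCK}. Case (b) establishes the range suggested in \cite{BCK}: the random sequence of growth $k^c$ is universally $L^1$-good for every $1<c<3$. We do not obtain the $L^1$ theorem for all $\alpha<1$. It is left open for $\alpha>\frac12$ in general, and for $\alpha\geq\frac23$ in the abelian case.

The proofs in \cite{LaV,CLZ,BCK} transfer the problem to $\Zdb$ and use a Calder\'on--Zygmund decomposition there. We work directly with $T$. A filling scheme separates the different heights of $x$. We then make an $L^2$ estimate with respect to a weight built from an Abel mean. The weight is subinvariant, so the operator remains a contraction on the weighted space, and it damps the region which a Calder\'on--Zygmund decomposition would remove. This reduces the maximal inequality to an estimate, at a single scale, for positive contractions on $L^2(M)$. As in \cite{LaV,Ch,BCK}, the summation over scales rests on a gain in the ratio between the height and the number of selected times.

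The single-scale estimate has to remove the logarithm from the Fourier bound for the random kernel. We replace the Fourier transform by a Gaussian vector, and we dominate its square by a constant plus a function of high Hermite rank. The values of this function behave like independent random variables. For $\alpha\leq\frac12$, we use this to split the multiplier into a bounded part and a part with a uniformly small kernel, which gives an estimate for Hilbert space valued functions. For scalar functions, we combine the near independence with random sampling, a device which is also central in \cite{BCK}.

Section \ref{S2} fixes the notation. Section \ref{S3} contains the filling scheme and the weighted contraction, and Section \ref{S4} derives from them a criterion for maximal inequalities. The probabilistic work is done in Section \ref{S5}. The ergodic theorems are proved in Section \ref{S6}.

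\section{Definitions and background}\label{S2}

Throughout, $(M,\tau)$ is a von Neumann algebra with a normal semifinite faithful trace, and $L^p(M)$ is the associated non-commutative $L^p$-space; see \cite{PX}. We write $\supp(x)$ for the support of a positive operator $x$, and $e^\perp=1-e$ for a projection $e$. Any sequence of projections satisfies
\begin{equation}\label{Wedge}
\tau\Bigl(\bigl(\textstyle\bigwedge_ie_i\bigr)^\perp\Bigr)\leq\sum_i\tau(e_i^\perp).
\end{equation}
We say that $x_m\to x$ b.a.u.\ if, for each $\varepsilon>0$, some projection $e$ with $\tau(e^\perp)\leq\varepsilon$ satisfies $\norm{e(x_m-x)e}_\infty\to0$. We set
\[
\Phi(t)=t\log\log(16+t),\qquad t\geq0,
\]
and we let $L\log\log L(M)$ be the space of all $x\in L^1(M)$ with $\tau(\Phi(|x|))<\infty$. Like $L^1(M)$, it is spanned by its positive elements.

A positive Dunford--Schwartz operator is a positive linear map $T\colon M\to M$ with $T(1)\leq1$ and $\tau\circ T\leq\tau$. It induces a positive contraction on each $L^p(M)$, still denoted by $T$. Let $A_N=\frac1N\sum_{n=1}^NT^n$. We will use Yeadon's theorem \cite{Ye} in the following form.

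\begin{theorem}\label{Yeadon}
There is an absolute constant $C$ such that, for $x\in L^1(M)_+$ and $\lambda>0$, some projection $e$ satisfies $\tau(e^\perp)\leq C\norm{x}_1/\lambda$ and $eA_N(x)e\leq\lambda$ for all $N\geq1$. Moreover, there is a linear contraction $P_1$ on $L^1(M)$ such that $A_N(x)\to P_1(x)$ b.a.u.\ for all $x\in L^1(M)$.
\end{theorem}

Fix $0<\alpha<1$ and put $\beta=1-\alpha$. Let $(X_n)$ and $(n_k)$ be as in the introduction, defined on a probability space $(\Omega,\Pdb)$. Set
\[
W_N=\sum_{n=1}^Nn^{-\alpha},\qquad R_N=\sum_{n=1}^NX_n,\qquad V_m=\frac1m\sum_{k=1}^mT^{n_k}.
\]
There is an event $\Omega_0$ of probability one on which
\begin{equation}\label{LLN}
R_N\sim W_N\sim\beta^{-1}N^\beta
\end{equation}
and
\begin{equation}\label{SZ}
\sup_{|z|=1}\Bigl|\sum_{n=1}^N(X_n-n^{-\alpha})z^n\Bigr|^2\leq C_\omega N^\beta\log(2N),\qquad N\geq1.
\end{equation}
The standard estimate \eqref{SZ} follows from Bernstein's inequality on a net of $O(N)$ points of the circle and the Borel--Cantelli lemma (see \cite[Section 3]{BCK} or \cite[Section 5]{LZ} for this argument). Taking $z=1$ gives \eqref{LLN}.

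For $j\geq0$, let $r_j=2^{\beta j}$ and define two kernels, supported on $0\leq n<2^j$, by
\[
\mu_j(n)=\frac{X_{2^j+n}}{r_j},\qquad
\nu_j(n)=\frac{X_{2^j+n}-(2^j+n)^{-\alpha}}{r_j}.
\]
Then
\begin{equation}\label{Mean}
0\leq\mu_j(n)-\nu_j(n)\leq2^{-j}.
\end{equation}
For an operator $S$ we write $\nu_j(S)=\sum_n\nu_j(n)S^n$, and likewise for $\mu_j$. On $\Omega_0$, \eqref{SZ} and von Neumann's inequality give
\begin{equation}\label{vN}
\norm{\nu_j(S)}^2\leq C_\omega(j+1)\,r_j^{-1}
\end{equation}
for every Hilbert space contraction $S$.

\section{Preliminary results}\label{S3}

In this section $T$ is a positive Dunford--Schwartz operator on $M$.

\subsection{A filling scheme along a subsequence}

We let $x$ evolve under $T$ and remove a layer of height one at each selected time. This is a variant of the filling scheme of Chacon and Ornstein \cite{CO}.

\begin{lemma}\label{Fill}
Let $n_1<n_2<\cdots$ be positive integers and let $x\in L^1(M)_+$. There exist $z_k,d_k\in L^1(M)_+$, $k\geq1$, such that:
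\begin{itemize}
\item[(1)] $T^{n_k}(x)=z_k+\sum_{l=1}^kT^{n_k-n_l}(d_l)$ for all $k\geq1$;
\item[(2)] $\supp(z_k)\leq d_k\leq1$ for all $k\geq1$;
\item[(3)] $\sum_{l>k}\norm{d_l}_1\leq\tau((x-k)_+)$ for all $k\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Start from $n_0=0$ and $z_0=x$, and use the functional calculus to define
\[
y_k=T^{n_k-n_{k-1}}(z_{k-1}),\qquad z_k=(y_k-1)_+,\qquad d_k=\min(y_k,1).
\]
Since $y_k=z_k+d_k$, part (1) follows by induction. Part (2) holds because $\supp(z_k)=\chi_{(1,\infty)}(y_k)$.

If $y\in L^1(M)_+$ and $t>0$, then $T(y)-t\leq T((y-t)_+)$. Compressing by $\chi_{(t,\infty)}(T(y))$ and taking the trace, we get $\tau((T(y)-t)_+)\leq\tau((y-t)_+)$. Hence
\[
\tau((z_k-t)_+)=\tau((y_k-t-1)_+)\leq\tau((z_{k-1}-t-1)_+),\qquad t\geq0.
\]
By iteration, $\norm{z_k}_1\leq\tau((x-k)_+)$. As $\norm{d_l}_1\leq\norm{z_{l-1}}_1-\norm{z_l}_1$, this proves (3).
\end{proof}

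\subsection{A change of density for positive maps}

The interpolation argument below is the one used for the monotonicity of sandwiched R\'enyi divergences \cite{Be,MR}. It does not require complete positivity.

\begin{lemma}\label{Density}
Let $\rho\in M$ satisfy $\rho\geq1$ and $T(\rho)\leq\rho$. Then
\[
S(y)=\rho^{-1/4}\,T(\rho^{1/4}y\rho^{1/4})\,\rho^{-1/4}
\]
defines a positive contraction on $L^2(M)$.
\end{lemma}

\begin{proof}
Consider the bounded analytic family
\[
S_z(y)=\rho^{-z/2}\,T(\rho^{z/2}y\rho^{z/2})\,\rho^{-z/2},\qquad 0\leq\operatorname{Re}z\leq1.
\]
The map $S_0=T$ is a contraction on $L^1(M)$. The map $S_1$ is positive and $S_1(1)\leq1$, so it is a contraction on $M$. Changing $\operatorname{Im}z$ only composes these maps with multiplications by unitaries. By Stein's interpolation theorem, $S=S_{1/2}$ is a contraction on $L^2(M)$. It is clearly positive.
\end{proof}

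\section{A criterion for weak-type maximal inequalities}\label{S4}

We fix $\omega\in\Omega_0$. The criterion involves the following hypothesis on $(M,\tau)$ and on the kernels $\nu_j$.

\begin{itemize}
\item[(H)] There is a constant $K$ such that, for every $j\geq0$, every positive contraction $S$ on $L^2(M)$ and every $y\in L^2(M)_+$,
\[
\norm{\nu_j(S)y}_2^2\leq K\bigl(a+\sqrt{ab}\,\bigr),
\]
where $a=r_j^{-1}\norm{y}_2^2$ and $b=2^{-j}\sum_{0\leq n<2^{j+1}}\tau(y\,S^ny)$.
\end{itemize}
In this section, implicit constants depend only on $\alpha$, on $\omega$ and, when (H) is assumed, on $K$.

\begin{proposition}\label{Criterion}
Let $T$ be a positive Dunford--Schwartz operator on $M$, let $x\in L^1(M)_+$ and let $\lambda>0$.
\begin{itemize}
\item[(1)] If {\rm (H)} holds, there is a projection $e$ such that
\[
\tau(e^\perp)\lesssim\norm{x}_1/\lambda\qquad\text{and}\qquad\sup_m\norm{eV_m(x)e}_\infty\lesssim\lambda.
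\]
\item[(2)] Without {\rm (H)}, the same is true with $\tau(\Phi(x/\lambda))$ in place of $\norm{x}_1/\lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $\lambda=1$. Set
\[
E_j=\{k:2^j\leq n_k<2^{j+1}\},\qquad x_j=r_j^{-1}\sum_{k\in E_j}T^{n_k}(x).
\]
By \eqref{LLN}, $|E_j|\lesssim r_j$, and $m\gtrsim r_J$ whenever $m\in E_J$. For such $m$ we have $0\leq V_m(x)\lesssim\sum_{j\leq J}2^{-\beta(J-j)}x_j$. It is therefore enough to bound $ex_je$ uniformly in $j$.

Let $z_k,d_k$ be given by Lemma \ref{Fill}, and let $m_i=\sum_{l\in E_i}\norm{d_l}_1$, so that $\sum_im_i\leq\norm{x}_1$. For $0\leq i<j$, the positive operator $g_{ij}=\sum_{l\in E_i}T^{2^j-n_l}(d_l)$ satisfies
\begin{equation}\label{gij}
\norm{g_{ij}}_\infty\lesssim r_i,\qquad\norm{g_{ij}}_1\leq m_i.
\end{equation}
For each $j$, let $j^*\in\{0,\ldots,j\}$ be an index to be chosen later, and put $g_j=\sum_{i<j^*}g_{ij}$. Lemma \ref{Fill}(1) shows that $g_j\leq T^{2^j}(x)$ and that
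\begin{equation}\label{Dec}
x_j=r_j^{-1}\sum_{k\in E_j}z_k+u_j+\mu_j(T)g_j.
\end{equation}
Here $u_j\geq0$ collects the contributions of those $d_l$ for which $n_l\geq2^{j^*}$, so that
\begin{equation}\label{uj}
\norm{u_j}_1\lesssim\sum_{i=j^*}^jm_i.
\end{equation}

To handle the last term of \eqref{Dec}, let $\theta_j=\exp(-2^{-j})$ and introduce the weight
\[
\rho_j=1+2^{-j}\sum_{n\geq0}(\theta_jT)^n(g_j)\ \in M.
\]
Then $\theta_jT(\rho_j)\leq\rho_j$. Lemma \ref{Density}, applied to $\theta_jT$ and $\rho_j$, yields a positive contraction $S_j$ on $L^2(M)$. Consider the self-adjoint operator
\[
w_j=\nu_j(S_j)\bigl(\rho_j^{-1/4}g_j\rho_j^{-1/4}\bigr)=\rho_j^{-1/4}\bigl(\nu_j(\theta_jT)g_j\bigr)\rho_j^{-1/4},
\]
and let $c_j=\rho_j^{1/4}(w_j-1)_+\rho_j^{1/4}$. We have $\theta_j^n\geq\frac13$ for $n<2^j$, and $\rho_j^{1/2}\leq\rho_j$. Hence \eqref{Mean} gives
\begin{equation}\label{Dom}
\mu_j(T)g_j\leq3\mu_j(\theta_jT)g_j\leq3\rho_j+3\rho_j^{1/4}w_j\rho_j^{1/4}\leq6\rho_j+3c_j.
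\end{equation}
The left and right supports of $\rho_j^{1/4}(w_j-1)_+^{1/2}$ are $\supp(c_j)$ and $\chi_{(1,\infty)}(w_j)$. They have the same trace, so $\tau(\supp(c_j))\leq\norm{w_j}_2^2$.

Let $e_0$ be the projection given by Theorem \ref{Yeadon} for $x$ and $\lambda=1$. Since $g_j\leq T^{2^j}(x)$, we have $e_0\sum_{n=0}^NT^n(g_j)\,e_0\leq2^j+N$. Summation by parts gives
\begin{equation}\label{rho}
e_0\rho_je_0\leq1+2^{-j}(1-\theta_j)\sum_{N\geq0}\theta_j^N(2^j+N)\leq3.
\end{equation}
Now define
\[
e=e_0\wedge\bigwedge_k\supp(z_k)^\perp\wedge\bigwedge_j\bigl(\chi_{[0,1]}(u_j)\wedge\supp(c_j)^\perp\bigr).
\]
By \eqref{Dec}, \eqref{Dom} and \eqref{rho}, $0\leq ex_je\leq19$ for all $j$. By \eqref{Wedge} and Lemma \ref{Fill},
\begin{equation}\label{Size}
\tau(e^\perp)\lesssim\norm{x}_1+\sum_j\norm{u_j}_1+\sum_j\norm{w_j}_2^2.
\end{equation}

To prove (1), take $j^*=j$. Then $\sum_j\norm{u_j}_1\lesssim\norm{x}_1$ by \eqref{uj}. We apply (H) to $S_j$ and $y=\rho_j^{-1/4}g_{ij}\rho_j^{-1/4}$, for $i<j$. By \eqref{gij}, $a\lesssim2^{-\beta(j-i)}m_i$. Furthermore,
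\[
b\leq\tau\Bigl(g_{ij}\,\rho_j^{-1/2}\Bigl[2^{-j}\sum_{n\geq0}(\theta_jT)^n(g_{ij})\Bigr]\rho_j^{-1/2}\Bigr)\leq\tau(g_{ij})\leq m_i,
\]
because the operator in square brackets is at most $\rho_j$. Summing over $i$, we obtain
\[
\norm{w_j}_2\lesssim\sum_{i<j}2^{-\beta(j-i)/4}m_i^{1/2}.
\]
Young's inequality gives $\sum_j\norm{w_j}_2^2\lesssim\sum_im_i\leq\norm{x}_1$, and (1) follows from \eqref{Size}.

To prove (2), we estimate logarithmically many scales in $L^1$, in the spirit of \cite{STW}. Take
\[
j^*=\max\bigl\{0,\ j-\lceil3\beta^{-1}\log_2(j+1)\rceil\bigr\}.
\]
Then $\norm{g_j}_2^2\lesssim(j+1)^{-3}r_j\norm{x}_1$ by \eqref{gij}, so \eqref{vN} gives $\sum_j\norm{w_j}_2^2\lesssim\norm{x}_1$. A given $i$ satisfies $j^*\leq i\leq j$ for $O(\log(i+2))$ values of $j$. Put $L(t)=\log\log(16+t)$. Since $\log(i+2)\lesssim L(l)$ for $l\in E_i$, \eqref{uj} and Lemma \ref{Fill}(3) yield
\begin{align*}
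\sum_j\norm{u_j}_1&\lesssim\sum_lL(l)\norm{d_l}_1\\
&\leq L(1)\norm{x}_1+\sum_{k\geq1}\bigl(L(k+1)-L(k)\bigr)\tau((x-k)_+)\\
&\leq\tau\bigl(xL(x+1)\bigr)\lesssim\tau(\Phi(x)).
\end{align*}
In view of \eqref{Size}, this proves (2).
\end{proof}

\section{An $L^2$ estimate for the random kernels}\label{S5}

This section is devoted to the following result.

\begin{proposition}\label{Random}
Let $0<\alpha<\frac23$. For almost every $\omega$ there is a constant $K$ with which {\rm (H)} holds for every abelian $(M,\tau)$ and, if $\alpha\leq\frac12$, for every $(M,\tau)$.
\end{proposition}

We work at a single scale $j$, which is assumed to be large in terms of $\alpha$. Implicit constants now depend only on $\alpha$. We set
\[
Q=2^{j+1},\quad G=\Zdb/Q\Zdb,\quad p=\sqrt j,\quad\delta=\tfrac1{20}\bigl(\beta-\tfrac13\bigr),\quad q=\lceil2/\delta\rceil.
\]
Note that $0<\delta<\frac1{30}$. Norms of functions on $G$ refer to the counting measure, and $\norm{\cdot}_{L^s}$ denotes the norm of a random variable. The standard Gaussian measure on $\Rdb$ is denoted by $\gamma$. We use symmetrization, the contraction principle and Gaussian concentration freely; see \cite{LT}. If $Y$ is a centred Gaussian vector in $\Rdb^G$ with variances at most one, then
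\begin{equation}\label{Max}
\bignorm{\norm{Y}_\infty}_{L^s}\lesssim Q^{1/j}\sqrt j\lesssim\sqrt j,\qquad1\leq s\leq j.
\end{equation}

\subsection{Functions of weakly correlated Gaussian variables}

\begin{definition}
A centred Gaussian vector $Y$ in $\Rdb^G$, with covariance matrix $\Sigma$, is called $\ell$-regular if its coordinates have variance one and every principal submatrix of $\Sigma-I$ of order at most $\ell$ has operator norm at most $Q^{-\delta}$.
\end{definition}

Moment bounds for functions of high Hermite rank go back to Taqqu \cite{Ta}. We need moments whose order is a power of $Q$. For this we use the Gaussian H\"older inequality of \cite[Theorem 1]{CDP}: if $(Y_i')$ is a centred Gaussian vector with unit variances and covariance at most $2I$, then
\begin{equation}\label{Holder}
\Edb\prod_i|F_i(Y_i')|\leq\prod_i\norm{F_i}_{L^2(\gamma)}.
\end{equation}

\begin{lemma}\label{Moments}
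Let $Y$ be $\ell$-regular, and let $F\colon\Rdb\to[-1,1]$ be orthogonal in $L^2(\gamma)$ to all polynomials of degree less than $q$. The following hold for arbitrary real coefficients.
\begin{itemize}
\item[(1)] If $\ell$ is even, then $\bignorm{\sum_\xi c_\xi F(Y_\xi)}_{L^\ell}\lesssim\sqrt\ell\,\norm{c}_2$.
\item[(2)] If $\ell\geq160$, then $\bignorm{\sum_{\xi\neq\eta}c_{\xi\eta}F(Y_\xi)F(Y_\eta)}_{L^{80}}\lesssim\norm{c}_{\HS}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E\subset G$ with $|E|\leq\ell$, and put $t=Q^{-\delta/2}$. The restriction of $I+t^{-2}(\Sigma-I)$ to $E$ has unit diagonal and lies between $0$ and $2I$. Let $Y'$ be a centred Gaussian vector with this covariance. Then $Y|_E$ has the law of $tY'+\sqrt{1-t^2}Z$, where $Z$ is an independent standard Gaussian vector. Integrating out $Z$ applies the Ornstein--Uhlenbeck operator in each coordinate. This operator preserves the bound $1$. It multiplies the Hermite polynomial of degree $k$ by $t^k$, so it maps $F$ to a function of $L^2(\gamma)$-norm at most $t^q\leq Q^{-1}$. By \eqref{Holder},
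\[
\Bigl|\Edb\prod_{\xi\in E}F(Y_\xi)^{m_\xi}\Bigr|\leq Q^{-|\{\xi\,:\,m_\xi=1\}|}
\]
for all positive integers $m_\xi$.

Let $(\zeta_\xi)$ be independent, equal to $2$ with probability $\frac13$ and to $-1$ otherwise. Then $\Edb\zeta_\xi=0$ and $\Edb\zeta_\xi^m\geq1$ for $m\geq2$. So the right-hand side above is at most $\Edb\prod_{\xi\in E}(Q^{-1}+\zeta_\xi)^{m_\xi}$. Expanding the powers, we see that the norms in (1) and (2) can only increase when the coefficients are replaced by their absolute values and $F(Y_\xi)$ by $Q^{-1}+\zeta_\xi$.

Now (1) follows from Hoeffding's inequality and $Q^{-1}\norm{c}_1\leq\norm{c}_2$. In (2) we obtain a multilinear polynomial of degree two in $(\zeta_\xi)$. Its $L^2$-norm is $\lesssim\norm{c}_{\HS}$ by the Cauchy--Schwarz inequality, and its $L^{80}$-norm is comparable by hypercontractivity.
\end{proof}

The required orthogonality can be arranged at little cost. Fix real functions $\psi_0,\ldots,\psi_q\in C_c^\infty(\Rdb)$ which are biorthogonal to $1,y,\ldots,y^q$ in $L^2(\gamma)$, and set
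\[
F^\circ=F-\sum_{i=0}^q\Bigl(\int F(y)y^i\,d\gamma(y)\Bigr)\psi_i.
\]
Then $F^\circ$ is orthogonal to all polynomials of degree at most $q$, and
\begin{equation}\label{Corr}
\norm{F-F^\circ}_{C^2(\Rdb)}\lesssim\norm{F}_{L^2(\gamma)}.
\end{equation}
We also fix a smooth function $\kappa$ on $\Rdb$ such that $\kappa=0$ on $(-\infty,0]$, $0\leq\kappa'\leq1$, and $\kappa'=1$ on $[1,\infty)$. Thus $t-1\leq\kappa(t)\leq t_+$.

\subsection{A splitting lemma for Gaussian vectors}

Let $U$ be the Hartley matrix,
\[
U_{\xi n}=Q^{-1/2}\bigl(\cos(2\pi\xi n/Q)+\sin(2\pi\xi n/Q)\bigr),\qquad\xi,n\in G.
\]
It is symmetric and orthogonal, and $|U_{\xi n}|^2\leq2/Q$. For $v\in\Rdb^G$, define
\[
\norm{v}_*=\inf\bigl\{\norm{v'}_\infty+\norm{Uv''}_\infty:\ v=v'+v''\bigr\}.
\]
This norm satisfies $\norm{Uv}_*=\norm{v}_*\leq\norm{v}_\infty$ and
\begin{equation}\label{Dual}
|\langle v,w\rangle|\leq\norm{v}_*\max\{\norm{w}_1,\norm{Uw}_1\}.
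\end{equation}
For $h\geq\sqrt Q$, let $\mathcal G(h)$ be the class of $160$-regular vectors with $\norm{\Sigma}_{\HS}\leq h$, and let
\[
\Gamma(h)=\sup_{Y\in\mathcal G(h)}\bignorm{\norm{Y}_*}_{L^p}.
\]
By \eqref{Max}, $\Gamma(h)\lesssim\sqrt j$. We remove the factor $\sqrt j$ by truncating alternately on the two sides of $U$. Iterated truncation is used in a similar way to construct Kashin representations in \cite{LV}. The next lemma shows that the remainder after one truncation is again controlled by a vector of the same class. We write $F(Y)$ for the vector $(F(Y_\xi))_{\xi\in G}$.

\begin{lemma}\label{Step}
Let $F\in C^2(\Rdb)$ be real and orthogonal in $L^2(\gamma)$ to all polynomials of degree at most $q$. Assume that $\norm{F'}_{L^2(\gamma)}\leq\frac12$ and $|F'|,|F''|\leq B$, where $1\leq B\leq j^7$ and $B^4h\leq Q^{5/6}$. Then
\[
\bignorm{\norm{F(Y)}_*}_{L^p}\leq2\,\Gamma(2B^2h)+2,\qquad Y\in\mathcal G(h).
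\]
\end{lemma}

\begin{proof}
Let $Y'$ be an independent copy of $Y$, and let $D$ be the diagonal matrix with entries $F'(Y_n)$. Since $\Edb F(Y)=0$, the Maurey--Pisier inequality \cite[Theorem 2.2]{P}, which is valid for any norm, reads
\begin{equation}\label{MP}
\bignorm{\norm{F(Y)}_*}_{L^p}\leq\tfrac\pi2\bignorm{\norm{DY'}_*}_{L^p}=\tfrac\pi2\bignorm{\norm{UDY'}_*}_{L^p}.
\end{equation}
Conditionally on $Y$, the vector $UDY'$ is Gaussian with covariance $\Sigma'=UD\Sigma DU$, that is,
\[
\Sigma'_{\xi\eta}=\sum_nU_{\xi n}U_{\eta n}F'(Y_n)^2+\sum_{n\neq m}U_{\xi n}U_{\eta m}\Sigma_{nm}F'(Y_n)F'(Y_m).
\]
The first sum has mean $\sigma^2I_{\xi\eta}$, where $\sigma=\norm{F'}_{L^2(\gamma)}$. It is a $4B^2Q^{-1/2}$-Lipschitz function of $Y$, and $\Sigma\leq hI$. By Gaussian concentration, its deviation from the mean has $L^{80}$-norm $\lesssim(B^4h/Q)^{1/2}\leq Q^{-1/12}$. Integration by parts shows that $F'$ is orthogonal to the polynomials of degree less than $q$. So Lemma \ref{Moments}(2) applies to $F'/B$, and the second sum has $L^{80}$-norm $\lesssim B^2h/Q\leq Q^{-1/6}$. By Markov's inequality and a union bound,
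\begin{equation}\label{Good}
\max_{\xi,\eta}\bigl|\Sigma'_{\xi\eta}-\sigma^2I_{\xi\eta}\bigr|\leq Q^{-1/30}
\end{equation}
outside an event of probability $O(Q^{-2})$.

Fix a value of $Y$ for which \eqref{Good} holds. Add independent centred Gaussian variables to the coordinates of $UDY'$ so as to make all variances equal to one. By Jensen's inequality, this does not decrease the $p$-th moment of the norm. The new vector is $160$-regular, because $160\,Q^{-1/30}\leq Q^{-\delta}$. Its covariance has Hilbert--Schmidt norm at most $B^2h+\sqrt Q\leq2B^2h$. So the event \eqref{Good} contributes at most $\Gamma(2B^2h)$ to the last norm in \eqref{MP}. By \eqref{Max}, its complement contributes $O(Q^{-2/p}B\sqrt j)$, which is at most $1$ since $Q^{-2/p}\leq4^{-\sqrt j}$.
\end{proof}

\begin{lemma}\label{Split}
We have $\Gamma(Q^{0.81})\lesssim1$.
\end{lemma}

\begin{proof}
Let $F(y)=\kappa(y-L)-\kappa(-y-L)$. Both $F$ and $F'$ tend to $0$ in $L^2(\gamma)$ as $L\to\infty$. By \eqref{Corr}, we can fix $L$ and $B$, depending only on $\alpha$, so that $4F^\circ$ satisfies the conditions imposed on the function in Lemma \ref{Step}. Moreover $|y-F^\circ(y)|\lesssim1$, so $\norm{Y}_*\leq C+\norm{F^\circ(Y)}_*$. Hence
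\[
\Gamma(h)\leq C'+\tfrac12\Gamma(2B^2h)\qquad\text{whenever }B^4h\leq Q^{5/6}.
\]
Starting from $h=Q^{0.81}$, we may apply this inequality $\lceil\log_2j\rceil$ times, since this multiplies $h$ by at most a fixed power of $j$. We conclude with the bound $\Gamma\lesssim\sqrt j$.
\end{proof}

\subsection{Two estimates for Gaussian multipliers}

If $\alpha\leq\frac12$, let $\mathcal F$ be the class of all functions from $G$ to a real Hilbert space. If $\frac12<\alpha<\frac23$, let $\mathcal F$ be the class of all functions $G\to[0,\infty)$. For $f\in\mathcal F$, write $\widehat f(\xi)=\sum_nf(n)\exp(-2\pi in\xi/Q)$ and
\[
\varphi_f(n)=\sum_m\langle f(m+n),f(m)\rangle,\qquad w_f(\xi)=Q^{-1}\norm{\widehat f(\xi)}^2.
\]
The function $w_f$ is even. Consequently, for every real function $\nu$ on $G$,
\begin{equation}\label{Planch}
\norm{w_f}_1=\norm{f}_2^2,\qquad Uw_f=Q^{-1/2}\varphi_f,\qquad\norm{\nu*f}_2^2=Q\,\langle(U\nu)^2,w_f\rangle,
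\end{equation}
where squares are taken coordinatewise. We define a seminorm on $\Rdb^G$ by
\[
[v]^2=\sup\bigl\{\langle v^2,w_f\rangle:\ f\in\mathcal F,\ \norm{f}_2\leq1,\ \norm{f}_2^2\norm{\varphi_f}_1\leq Q^\alpha\bigr\}.
\]
It is monotone in $|v|$, and $[v]\leq\norm{v}_\infty$. By homogeneity,
\begin{equation}\label{Hom}
\langle v^2,w_f\rangle\leq[v]^2\bigl(\norm{f}_2^2+Q^{-\alpha/2}\norm{f}_2\norm{\varphi_f}_1^{1/2}\bigr),\qquad f\in\mathcal F.
\end{equation}

\begin{lemma}\label{Gauss}
Let $d=\lceil Q^{1/3}\rceil$ and $\ell=2jd$. Let $Y$ be $\ell$-regular. If $\alpha\leq\frac12$, assume also that $\norm{\Sigma}_{\HS}\leq Q^{4/5}$. Then $\norm{[Y]}_{L^p}\lesssim1$.
\end{lemma}

\begin{proof}
The event $\norm{Y}_\infty>j$ has probability at most $2Q\exp(-j^2/2)$. By \eqref{Max} and the Cauchy--Schwarz inequality, it contributes $O(1)$. We therefore assume that $\norm{Y}_\infty\leq j$. Let $f$ be as in the definition of $[\,\cdot\,]$. If $\norm{f}_2\leq1/j$, then $\langle Y^2,w_f\rangle\leq1$. So we also assume that $\norm{f}_2>1/j$.

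For $1\leq L\leq j^2$, let $F_L(y)=\kappa(y^2-L)-\kappa(y^2-2j^2)$. This function vanishes for $y^2\leq L$, and it satisfies
\[
0\leq F_L(y)\leq y^2,\qquad|F_L'(y)|\leq2|y|,\qquad\norm{F_L}_{C^2(\Rdb)}\lesssim j^2.
\]
In particular, $F_L$ and $F_L'$ have $L^2(\gamma)$-norms $\lesssim L^{-2}$. By \eqref{Corr},
\begin{equation}\label{Square}
y^2\leq CL+F_L^\circ(y),\qquad|y|\leq j.
\end{equation}

Suppose first that $\alpha\leq\frac12$. For a small constant $c>0$, Lemma \ref{Step} applies to $cL^2F_L^\circ$, with $B=j^7$ and $h=Q^{4/5}$. Together with Lemma \ref{Split}, it gives
\begin{equation}\label{FL}
\bignorm{\norm{F_L^\circ(Y)}_*}_{L^p}\lesssim L^{-2}.
\end{equation}
Let $L$ be the power of two with $L\leq\norm{f}_2^{-2}<2L$. Then $1\leq L\leq j^2$ and $\norm{w_f}_1\leq L^{-1}$. Since $\alpha\leq\frac12$, \eqref{Planch} gives $\norm{Uw_f}_1\leq2L$. By \eqref{Square} and \eqref{Dual}, $\langle Y^2,w_f\rangle\leq C+2L\norm{F_L^\circ(Y)}_*$. Therefore
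\[
[Y]^2\lesssim1+\sum_LL\,\norm{F_L^\circ(Y)}_*,
\]
where $L$ runs over the powers of two in $[1,j^2]$. The result follows from \eqref{FL}.

Suppose now that $\frac12<\alpha<\frac23$, and set $s=j^2Q^\alpha$. Here $f\geq0$, so $\norm{f}_1^2=\norm{\varphi_f}_1\leq s\leq d^2$. We use Maurey's empirical method; compare the sampling argument of \cite{BCK}. Let $\mathcal D$ be the set of functions $d^{-1}\sqrt s\,(u_1+\cdots+u_d)$, where each $u_i$ is either zero or the indicator of a point of $G$. For $g,g'\in\mathcal D$, set $c_{g,g'}=Q^{-1}\operatorname{Re}\bigl(\widehat g\,\overline{\widehat{g'}}\bigr)$, and let
\[
Z=\max\bigl\{|\langle F_1^\circ(Y),c_{g,g'}\rangle|/\norm{c_{g,g'}}_2:\ g,g'\in\mathcal D,\ c_{g,g'}\neq0\bigr\}.
\]
There are at most $(Q+1)^{2d}$ pairs. By Lemma \ref{Moments}(1),
\begin{equation}\label{Z}
\norm{Z}_{L^\ell}\lesssim(Q+1)^{2d/\ell}j^2\sqrt\ell\lesssim j^{5/2}Q^{1/6}.
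\end{equation}
Keeping $Y$ and $f$ fixed, draw the $u_i$ independently, taking the indicator of $n$ with probability $f(n)/\sqrt s$ and zero with the remaining probability. Let $g$ be the resulting element of $\mathcal D$, let $g'$ be an independent copy, and let $\Edb'$ denote the expectation over these choices. Then $\Edb'c_{g,g'}=w_f$ and $\Edb'|\widehat g|^2\leq|\widehat f|^2+s/d$. Since $\sum_\xi|\widehat f(\xi)|^4\leq Q\norm{f}_1^2\norm{f}_2^2\leq Qs$, we obtain
\[
\Edb'\norm{c_{g,g'}}_2^2\leq Q^{-2}\sum_\xi\bigl(|\widehat f(\xi)|^2+s/d\bigr)^2\leq\frac2Q\Bigl(s+\frac{s^2}{d^2}\Bigr)\leq\frac{4s}Q.
\]
Hence $\langle F_1^\circ(Y),w_f\rangle\leq2Z\sqrt{s/Q}$. By \eqref{Square}, $[Y]^2\lesssim1+Z\sqrt{s/Q}$. By \eqref{Z}, the last term has $L^\ell$-norm $\lesssim j^{7/2}Q^{(\alpha-2/3)/2}\lesssim1$.
\end{proof}

\subsection{From Gaussian multipliers to positive contractions}

\begin{proof}[Proof of Proposition \ref{Random}]
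Regard $\nu_j$ as a function on $G$, and let $v_j=\sqrt{Qr_j}\,U\nu_j$. We first show that $\norm{[v_j]}_{L^p}\lesssim1$.

On an enlarged probability space, let $(\eta_n)_{n\in G}$ be independent Bernoulli variables of mean $2^{-\alpha j}$ such that $\eta_n\geq X_{2^j+n}$ for $0\leq n<2^j$. Their sum has mean $R=2r_j$. Let $(\gamma_n)_{n\in G}$ be an independent standard Gaussian vector, and set
\[
Y_0=\sqrt{Q/R}\;U\bigl((\eta_n\gamma_n)_{n\in G}\bigr).
\]
Symmetrization, the comparison of random signs with Gaussian variables and the contraction principle give $\norm{[v_j]}_{L^p}\lesssim\norm{[Y_0]}_{L^p}$. Conditionally on $\eta$, the vector $Y_0$ is Gaussian with covariance $\Sigma_0=(Q/R)\,U\operatorname{diag}(\eta)\,U$.

We use the restricted isometry theorem of Rudelson and Vershynin \cite[Section 3]{RV}. For an orthogonal matrix $U$ with entries $O(Q^{-1/2})$, it states that
\[
\Edb\max_{|E|\leq\ell}\bignorm{(\Sigma_0-I)_{E\times E}}\leq C\bigl(\ell R^{-1}\log^4Q\bigr)^{1/2},
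\]
provided that the right-hand side is at most $1$. For $\ell$ as in Lemma \ref{Gauss}, the right-hand side is $\lesssim j^{5/2}Q^{-10\delta}$. So the maximum is at most $Q^{-2\delta}$ with probability at least $1-Q^{-\delta}$.

Fix such an $\eta$. The variances of $Y_0$ then lie in $[\frac12,2]$. The vector $Y$ obtained by normalizing them is $\ell$-regular, because $4Q^{-2\delta}\leq Q^{-\delta}$. Its covariance $\Sigma$ satisfies
\[
\norm{\Sigma}_{\HS}^2\leq4\norm{\Sigma_0}_{\HS}^2=4(Q/R)\operatorname{tr}\Sigma_0\lesssim Q^{1+\alpha},
\]
so $\norm{\Sigma}_{\HS}\leq Q^{4/5}$ when $\alpha\leq\frac12$. Since $[Y_0]\leq\sqrt2\,[Y]$, Lemma \ref{Gauss} shows that these $\eta$ contribute $O(1)$ to $\norm{[Y_0]}_{L^p}$.

For arbitrary $\eta$, the variances of $Y_0$ are at most $2R^{-1}\sum_n\eta_n$, and this random variable has $L^p$-norm $O(1)$ because $p\leq R$. By \eqref{Max} and the Cauchy--Schwarz inequality, the exceptional $\eta$ contribute $O(Q^{-\delta/(2p)}\sqrt j)=O(1)$.

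Thus $\Pdb([v_j]>C)\leq\exp(-\sqrt j)$ for some constant $C$ and all large $j$. By the Borel--Cantelli lemma, $\sup_j[v_j]<\infty$ almost surely. In that case, \eqref{Planch} and \eqref{Hom} give
\begin{equation}\label{Conv}
r_j\norm{\nu_j*f}_2^2\leq C_\omega\bigl(\norm{f}_2^2+Q^{-\alpha/2}\norm{f}_2\norm{\varphi_f}_1^{1/2}\bigr)
\end{equation}
for all $j\geq0$ and all $f\in\mathcal F$. The finitely many small scales are absorbed in $C_\omega$.

Now let $S,y,a,b$ be as in (H). The Sz.-Nagy dilation theorem provides a unitary $\widetilde S$ on a Hilbert space containing $L^2(M)$, whose non-negative powers compress to those of $S$. The vectors $y_n=\widetilde S^ny$ satisfy
\[
\langle y_n,y_m\rangle=\tau(y\,S^{|n-m|}y)\geq0.
\]
Define $f$ on $G$, with values in their real span, by $f(-n)=y_n$ for $0\leq n<Q$. For $0\leq m<2^j$ we have $(\nu_j*f)(-m)=\widetilde S^m\nu_j(\widetilde S)y$. Hence
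\begin{gather*}
2^j\norm{\nu_j(S)y}_2^2\leq\norm{\nu_j*f}_2^2,\qquad\norm{f}_2^2=Qr_ja,\\
\norm{\varphi_f}_1=\sum_{0\leq n,m<Q}\langle y_n,y_m\rangle\leq Q^2b.
\end{gather*}
As $Q^{1-\alpha}\leq2r_j$, inequality \eqref{Conv} for this $f$ yields (H). This settles the case $\alpha\leq\frac12$, in which $f\in\mathcal F$.

Suppose finally that $\alpha>\frac12$ and that $M$ is abelian, so that $L^2(M)$ is a classical $L^2$-space. Compressing $S$ to the part of the measure space which carries the orbit of $y$, we may assume that the measure is $\sigma$-finite. By the Akcoglu--Sucheston theorem \cite{AS}, the dilation may then be chosen to be a positive invertible isometry on a space $L^2(X')$, in which $L^2(M)$ is positively embedded. Thus the $y_n$ are non-negative functions on $X'$. We apply \eqref{Conv} to the scalar functions $f_t(-n)=y_n(t)$ and integrate over $t\in X'$. Since $\int\norm{\varphi_{f_t}}_1\,dt=\norm{\varphi_f}_1$, the Cauchy--Schwarz inequality gives \eqref{Conv} for $f$, and (H) follows as before.
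\end{proof}

\section{The individual random ergodic theorems}\label{S6}

We can now state and prove the main result.

\begin{theorem}\label{Main}
Let $0<\alpha<1$. There is a measurable set $\Omega'\subset\Omega$ with $\Pdb(\Omega')=1$ such that the following holds for every $\omega\in\Omega'$, every $(M,\tau)$ and every positive Dunford--Schwartz operator $T$ on $M$.
\begin{itemize}
\item[(1)] Assume that $\alpha\leq\frac12$, or that $\alpha<\frac23$ and $M$ is abelian. Then, for every $x\in L^1(M)$ and $\lambda>0$, there is a projection $e$ with
\[
\tau(e^\perp)\leq C_\omega\frac{\norm{x}_1}{\lambda}\qquad\text{and}\qquad\sup_m\norm{eV_m(x)e}_\infty\leq\lambda,
\]
where $C_\omega$ depends only on $\alpha$ and $\omega$. Moreover, for every $x\in L^1(M)$,
\begin{equation}\label{Limit}
\frac1m\sum_{k=1}^mT^{n_k}(x)\to P_1(x),\qquad\frac1{W_N}\sum_{n=1}^NX_nT^n(x)\to P_1(x)\qquad\text{b.a.u.}
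\end{equation}
\item[(2)] For arbitrary $\alpha$ and $M$, \eqref{Limit} holds for every $x\in L\log\log L(M)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Omega'$ be $\Omega_0$, intersected when $\alpha<\frac23$ with the event given by Proposition \ref{Random}. The maximal inequality in (1) follows from Proposition \ref{Criterion}(1) and \eqref{Wedge}, on writing $x$ as a combination of four positive elements. The second average in \eqref{Limit} equals $(R_N/W_N)V_{R_N}(x)$. By \eqref{LLN}, it therefore suffices to prove that $V_m(x)\to P_1(x)$ b.a.u.

First let $x\in L^1(M)\cap M$. By summation by parts, $W_N^{-1}\sum_{n\leq N}n^{-\alpha}T^n(x)$ is a convex combination of $A_1(x),\ldots,A_N(x)$, in which the weight of each fixed term tends to zero. By Theorem \ref{Yeadon}, it converges b.a.u.\ to $P_1(x)$. Fix an integer $s>2/\beta$ and let $N_k=k^s$. By \eqref{SZ} and von Neumann's inequality, the operators
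\[
D_k=W_{N_k}^{-1}\sum_{n\leq N_k}(X_n-n^{-\alpha})T^n(x)
\]
satisfy $\sum_k\norm{D_k}_2^2<\infty$. Choose $\varepsilon_k\downarrow0$ with $\sum_k\varepsilon_k^{-2}\norm{D_k}_2^2<\infty$. The projections $\bigwedge_{k\geq k_0}\chi_{[0,\varepsilon_k]}(|D_k|)$ then show that $D_k\to0$ b.a.u. Hence $V_m(x)\to P_1(x)$ b.a.u.\ along $m=R_{N_k}$. Since $R_{N_{k+1}}/R_{N_k}\to1$ and
\[
\norm{V_m(x)-V_{m'}(x)}_\infty\leq2(1-m'/m)\norm{x}_\infty,\qquad m'\leq m,
\]
the whole sequence converges.

We conclude by the usual Banach principle argument, as in \cite[Lemma 3.3]{CLZ}. Let $\Psi(t)=t$ in case (1) and $\Psi=\Phi$ in case (2). We may assume that $x\geq0$ and $\tau(\Psi(x))<\infty$. For each $\lambda>0$, $\tau(\Psi((x-t)_+/\lambda))\to0$ as $t\to\infty$. Let $\varepsilon>0$. By Proposition \ref{Criterion} and the contractivity of $P_1$, for each $i\geq1$ we can find $t_i>0$ and a projection $e_i$ with $\tau(e_i^\perp)\leq2^{-i}\varepsilon$ and
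\[
\sup_m\bignorm{e_i\,(V_m-P_1)\bigl((x-t_i)_+\bigr)\,e_i}_\infty\leq2^{-i}.
\]
By the bounded case, there is also a projection $e_i'$ with $\tau(e_i'^\perp)\leq2^{-i}\varepsilon$ such that $e_i'(V_m-P_1)(\min(x,t_i))e_i'\to0$ in norm. The projection $e=\bigwedge_i(e_i\wedge e_i')$ satisfies $\tau(e^\perp)\leq2\varepsilon$ and
\[
\limsup_m\norm{e(V_m(x)-P_1(x))e}_\infty\leq2^{-i}
\]
for every $i$. This completes the proof.
\end{proof}

Applying the theorem to composition operators on $L^\infty(X)$, we obtain the following classical statement.

\begin{corollary}
Let $0<\alpha<\frac23$. Almost surely, for every measure-preserving transformation $\sigma$ of a $\sigma$-finite measure space $X$ and every $f\in L^1(X)$, the averages $\frac1m\sum_{k=1}^mf\circ\sigma^{n_k}$ converge almost everywhere, and the associated maximal operator is of weak type $(1,1)$.
\end{corollary}

\begin{remark}
Proposition \ref{Criterion} is valid for all $\alpha<1$, so the restrictions in Theorem \ref{Main}(1) come only from Section \ref{S5}. The exponent $\frac12$ comes from the factor $Q^{-1/2}$ in \eqref{Planch}. The exponent $\frac23$ appears because the sampling argument needs about $Q^{1/3}$ nearly independent coordinates, whereas the covariance $\Sigma_0$ has rank about $Q^{1-\alpha}$. We do not know whether either exponent is a threshold for the ergodic theorem itself.
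\end{remark}

\end{document}
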